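\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Liouville theorems for Fujita equation]{Liouville theorems for Fujita equation with an arbitrary exponent and their applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two Liouville theorems for ancient solutions of polynomial growth to
\[\partial_tu-\Delta u=|u|^{p-1}u,\qquad x\in\R^n,\quad t<0.\]
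Both hold for all $n\ge1$ and $p>1$, with no sign condition. The first says that a suitable weak solution whose blow-downs converge to the ODE solution depends only on $t$. This extends a theorem of Wang, Wei and Wu to the exponents they left open, those for which $2\frac{p+1}{p-1}$ is an integer, and to solutions without a Morrey bound. It fails for exponential growth. The second assumes nothing about the blow-down: a nonzero classical solution whose entropy is at most slightly above that of the ODE solution is an ODE solution.

As applications, we obtain the sharp lower bound for the density at a blow-up point, and we show without any symmetry that almost every blow-up in a monotone family of initial data is of ODE type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the role of the ODE solutions
\begin{equation}\label{ode}
\pm\kappa(T-t)^{-\beta},\qquad \beta=\frac1{p-1},\quad \kappa=\beta^\beta,
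\end{equation}
in the blow-up theory of the Fujita equation
\begin{equation}\label{F}\tag{F}
\partial_tu-\Delta u=|u|^{p-1}u,\qquad p>1 .
\end{equation}
A blow-up at time $T$ is of Type I if $|u|\le C(T-t)^{-\beta}$, and of Type II otherwise. Below the Sobolev exponent $p_S=\frac{n+2}{(n-2)_+}$, Giga and Kohn \cite{GK85,GK87,GK89} showed that Type I singularities are modelled on \eqref{ode}. In the same range, Merle and Zaag \cite{MZ98,MZ00} proved that \eqref{ode} are the only nonzero ancient solutions with a Type I bound. For $p=p_S$ see Collot, Merle and Rapha\"el \cite{CMR}.

Above $p_S$ there are other self-similar profiles, and Type II blow-up occurs for every such exponent \cite{QS26}. Matano and Merle \cite{MM11} showed that ODE blow-up is nevertheless generic among radial solutions. Without symmetry, Wang, Wei and Wu \cite{WWW1} proved that $\pm\kappa$ have the least energy among nonzero bounded profiles. In \cite{WWW2} they proved a Liouville theorem: an ancient solution which obeys a scaling invariant Morrey bound, and has the ODE solution as a blow-down limit, is an ODE solution. Their proof requires that
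\[m=2\,\frac{p+1}{p-1}\]
is not an integer. This excludes, for instance, $p=2$, $3$ and $5$.

We remove this restriction. We also show that polynomial growth can replace the Morrey bound when the whole blow-down family converges, and that exponential growth cannot. For classical solutions we go further and drop the hypothesis on the blow-down: the ODE solutions are the only minimizers of entropy among nonzero ancient solutions, and there is a gap above the minimum.

\section{Setting and main results}

\subsection{Setting}
Throughout, $n\ge1$ and $p>1$ are arbitrary. We use the suitable weak solutions of \cite{WW,WWW2}.

\begin{defi}[Ancient solution]
An ancient solution is a distributional solution of \eqref{F} in $\R^n\times(-\infty,0)$, with $u\in L^{p+1}_{loc}$ and $\nabla u,\partial_tu\in L^2_{loc}$, such that
\begin{align}
\iint\Big[\Big(\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1}\Big)\partial_t\eta^2-|\partial_tu|^2\eta^2-2\eta\,\partial_tu\,\nabla u\cdot\nabla\eta\Big]&\ge0,\label{lei}\\
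\iint\Big[\Big(\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1}\Big)\operatorname{div}Y-DY(\nabla u,\nabla u)-\partial_tu\,\nabla u\cdot Y\Big]&=0\label{stat}
\end{align}
for all smooth compactly supported functions $\eta$ and vector fields $Y$. It has \emph{polynomial growth} if for each $\delta>0$ there are $C,N$ with
\begin{equation}\label{poly}
\int_{-r}^{-\delta}\int_{B_r}|u|^{p+1}\,dx\,dt\le Cr^N\qquad\text{for all large }r.
\end{equation}
\end{defi}

For a base point $z=(x_0,T)\in\R^{n+1}$, the self-similar transform of $u$ is
\[w_z(y,s)=e^{-\beta s}u(x_0+e^{-s/2}y,\,T-e^{-s}).\]
It is defined for $s<s_z$, where $s_z=+\infty$ if $T\le0$ and $s_z=-\log T$ if $T>0$. It solves
\begin{equation}\label{RF}\tag{RF}
\partial_sw=Lw+f(w),\qquad L=\Delta-\frac y2\cdot\nabla,\quad f(w)=|w|^{p-1}w-\beta w .
\end{equation}
The steady equation
\begin{equation}\label{SS}\tag{SS}
LW+f(W)=0
\end{equation}
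has the constant solutions $0$ and $\pm\kappa$. With $\rho=(4\pi)^{-n/2}e^{-|y|^2/4}$, the Giga--Kohn energy is
\[E(w)=\int_{\R^n}\Big[\frac{|\nabla w|^2}2+\frac{\beta w^2}2-\frac{|w|^{p+1}}{p+1}\Big]\rho\,dy,\qquad E(\kappa)=\frac{\kappa^{p+1}}m .\]

\begin{defi}[Entropy]
For an ancient solution of polynomial growth,
\[\Ent(u)=\sup_{z\in\R^n\times(-\infty,0]}\ \operatorname*{ess\,sup}_{s\in\R}E(w_z(s)).\]
\end{defi}

This is at most the supremum over $t$ of the entropy $\lambda(u(t))$ of \cite{WWW1}. The solutions in the class $\mathcal F_M$ of \cite{WWW2} satisfy
\[\int_{t_0-2r^2}^{t_0-r^2}\int_{B_r(x_0)}(|\nabla u|^2+|u|^{p+1})\le Mr^{n+2-m}\]
for all $x_0\in\R^n$, $t_0\le0$ and $r>0$. By a covering argument they have polynomial growth and finite entropy. We write $\mathcal S_M$ for the set of profiles of self-similar solutions in $\mathcal F_M$, and $u_\lambda(x,t)=\lambda^{2\beta}u(\lambda x,\lambda^2t)$.

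\subsection{Liouville theorems}

\begin{thm}\label{main1}
Let $u$ be an ancient solution of polynomial growth. Assume one of the following.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} $\Ent(u)<\infty$ (for example, $u\in\mathcal F_M$), and for some sequence $\lambda_k\to\infty$, $u_{\lambda_k}\to\kappa(-t)^{-\beta}$ in $L^{p+1}$ on some neighborhood of $\overline{B_{\sqrt{2n}}}\times\{-1\}$.
\item\label{B} $u_\lambda\to\kappa(-t)^{-\beta}$ in $L^{p+1}_{loc}(\R^n\times(-\infty,0))$ as $\lambda\to\infty$.
\end{enumerate}
Then $u\equiv\kappa(T-t)^{-\beta}$ for some $T\ge0$.
\end{thm}

Part \ref{A} contains \cite[Theorem 2.7]{WWW2}, which assumes $u\in\mathcal F_M$, $p>p_S$ and $m\notin\mathbb N$. Part \ref{B} involves no scaling invariant bound. It applies, for instance, to every bounded ancient solution. Some growth condition is necessary.

\begin{prop}\label{example}
For every $\eps>0$ there is a classical, spatially nonconstant ancient solution with $|u(x,t)|\le Ce^{\eps|x|}$ such that $u_\lambda\to\kappa(-t)^{-\beta}$ locally uniformly as $\lambda\to\infty$.
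\end{prop}

The second theorem has no hypothesis on the blow-down.

\begin{thm}[Low-entropy ancient solutions]\label{main2}
There is $\eps_0=\eps_0(n,p)>0$ with the following property. Let $u$ be an ancient solution of polynomial growth which is locally bounded in $\R^n\times(-\infty,t_0)$ for some $t_0\le0$. If
\[\Ent(u)\le E(\kappa)+\eps_0,\]
then $u\equiv0$, or $u\equiv\pm\kappa(T-t)^{-\beta}$ for some $T\ge0$.
\end{thm}

The closest earlier result is \cite[Corollary 2.9]{WWW2}. It allows weak solutions in $\mathcal F_M$, but needs $u\ge0$ and $p_S<p<\frac{n+1}{n-3}$, and it has no gap.

\subsection{Applications: blow-up in the Cauchy problem}
Let $u$ solve \eqref{F} with $u(\cdot,0)\in L^\infty(\R^n)$ and have maximal existence time $T<\infty$. Its density at $x$ is $\Theta(x)=\lim_{s\to+\infty}E(w_{(x,T)}(s))$. A tangent function at $x$ is an $L^{p+1}_{loc}(\R^{n+1})$ limit of $w_{(x,T)}(\cdot,s_k+\cdot)$ with $s_k\to+\infty$.

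\begin{thm}[Sharp density bound]\label{density}
At each $x\in\R^n$ exactly one of the following holds.
\begin{enumerate}
\item $\Theta(x)=0$, and $x$ is not a blow-up point.
\item $\Theta(x)=E(\kappa)$, $|u|\le C(n,p)(T-t)^{-\beta}$ near $(x,T)$, and $w_{(x,T)}(s)$ converges locally uniformly to $\kappa$ or to $-\kappa$.
\item $\Theta(x)\ge E(\kappa)+\eps_0$.
\end{enumerate}
The sets $\mathcal R^\pm$ of points in (2) with limit $\pm\kappa$ are relatively open in the blow-up set.
\end{thm}

For $p>p_S$ and $m\notin\mathbb N$, the openness, and the Type I bound near points with tangent function $\pm\kappa$, are in \cite[Theorem 2.12]{WWW2}.

\begin{coro}\label{profiles}
Let $W$ be a nonconstant solution of \eqref{SS}. Suppose that $W$ is a locally bounded element of $\mathcal S_M$, or that $W$ is a (possibly singular) tangent function of a solution of the Cauchy problem. Then $E(W)\ge E(\kappa)+\eps_0$.
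\end{coro}

\begin{thm}[Generic blow-up]\label{generic}
Let $u_0,\varphi\in L^\infty(\R^n)$ with $\varphi\ge\delta|u_0|^p$ for some $\delta>0$; for example $\varphi=1$ or $\varphi=|u_0|$. For almost every $\mu\in\R$, the solution with initial value $u_0+\mu\varphi$ is either global, or has a Type I blow-up with all blow-up points in $\mathcal R^+\cup\mathcal R^-$.
\end{thm}

\begin{rmk}
Two questions are not settled here.
\begin{enumerate}
\item Wang, Wei and Wu conjecture that $E(W)>E(\kappa)$ for \emph{every} nonconstant $W\in\mathcal S_M$, see \cite[Remark 4.3]{WWW2}. Corollary \ref{profiles} covers the profiles that arise at a first blow-up time, including Type II. It does not cover other singular profiles.
\item The solutions of Proposition \ref{example} change sign. We do not know whether, for $p\ge p_S$, the growth condition in Theorem \ref{main1}\ref{B} can be dropped when $u\ge0$.
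\end{enumerate}
\end{rmk}

\subsection{Difficulties and approaches}
When $m$ is an integer, sequences in $\mathcal F_M$ can lose energy to bubbles. A bubble can even sit on top of an ODE blow-up, as in Harada's example \cite{Har} for $n=6$, $p=2$. So the strong compactness of $\mathcal F_M$, on which \cite{WWW2} rests, is not available.

Our proof of Theorem \ref{main1} uses neither this compactness nor $\eps$-regularity. The bound $E(w)\le E(\kappa)$ lets the Gaussian $L^2$ norm of $w-\kappa$ control its $H^1$ and $L^{p+1}$ norms, and hence any bubbles. Levine's concavity argument \cite{Lev} then gives a doubling estimate for this norm, so we can linearize at $\kappa$ with no pointwise information. As in Merle and Zaag \cite{MZ98}, unwanted modes are excluded by moving the base point and applying a blow-up criterion. For the neutral modes we also use the Pohozaev identity of Giga and Kohn \cite{GK85}.

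For Theorem \ref{main2} we perturb the solution so that it forms an ODE singularity, and then apply the monotonicity formula. This scheme comes from mean curvature flow \cite{CIMW,IW} and was used for bounded profiles in \cite{WWW1}. The new step is the way the ODE singularity is produced. For a monotone family $v_\mu$, an auxiliary function of Friedman--McLeod type \cite{FM} gives $\partial_\mu v\ge\gamma|v|^p$, which we integrate in the \emph{parameter}. The blow-up is then of ODE type wherever the blow-up time is differentiable in $\mu$. Bounds on a solution obtained from the existence of a larger one appear in \cite{BCMR,QS25}. Generic regularity along monotone families was developed for other problems in \cite{FRS,CCMS}.

Section \ref{s3} collects preliminaries, and Section \ref{s4} shows that $\kappa$ is isolated. Sections \ref{s5} and \ref{s6} prove Theorem \ref{main1}. Sections \ref{s7} and \ref{s8} prove Theorem \ref{main2}. Section \ref{s9} contains the applications, and the appendix proves Proposition \ref{example}.

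\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item $L^q_w$ and $H^1_w$ are taken with respect to $\rho\,dy$. The norm of $L^q_w$ is $\|\cdot\|_q$. For $q=2$ we write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.
\item $K(w)=\|\nabla w\|^2+\beta\|w\|^2$ and $h(y)=|y|^2-2n$.
\item $G_z(x,t)=(4\pi(T-t))^{-n/2}e^{-|x-x_0|^2/(4(T-t))}$ for $z=(x_0,T)$.
\item $Q_r^-=B_r\times(-r^2,0)$. Positive constants $c,C$ may change from line to line.
\end{itemize}

\section{Preliminaries}\label{s3}

We use the following standard facts. One has $\||y|\phi\|\le C\|\phi\|_{H^1_w}$, and $H^1_w$ embeds compactly in $L^2_w$. The Hermite polynomials form an orthogonal basis of $L^2_w$, and $L+1$ acts on those of degree $j$ as $1-j/2$. Its kernel consists of the functions $Q_A=Ay\cdot y-2\tr A$, with $A$ a symmetric matrix, and
\begin{equation}\label{QA}
\langle Q_A,h\rangle=8\tr A,\qquad \||y|\nabla Q_A\|^2=2(n+2)\|\nabla Q_A\|^2 .
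\end{equation}
If $w\in H^1_w\cap L^{p+1}_w$ and $Lw+f(w)=R\in L^2_w$, testing with $w\rho$ gives
\begin{equation}\label{neh}
E(w)=\frac{K(w)}m-\frac{\langle R,w\rangle}{p+1}=\frac{\|w\|_{p+1}^{p+1}}m-\frac{\langle R,w\rangle}2 .
\end{equation}

\begin{defi}
Such a pair $(w,R)$ is a \emph{Pohozaev pair} if in addition $|y|\nabla w\in L^2_w$ and
\begin{equation}\label{poh}
\int(h+2m)|\nabla w|^2\rho=2\langle R,\ \beta hw-m\,y\cdot\nabla w\rangle .
\end{equation}
\end{defi}

Since $\|hw\|\le C\|w\|_{p+1}$, a Pohozaev pair satisfies
\begin{align}
\||y|\nabla w\|&\le C(\|\nabla w\|+\|w\|_{p+1}+\|R\|),\label{tight}\\
\Big|\int(h+2m)|\nabla w|^2\rho\Big|&\le C\|R\|(\|\nabla w\|+\|w\|_{p+1}+\|R\|).\label{poh2}
\end{align}

The next lemma is due to Giga and Kohn \cite{GK85,GK87} for classical solutions. We recall the computation to show that polynomial growth suffices.

\begin{lem}[Monotonicity formula]\label{mono}
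Let $u$ be an ancient solution of polynomial growth, $z=(x_0,T)\in\R^{n+1}$ and $w=w_z$.
\begin{enumerate}
\item $w\in H^1_{loc}((-\infty,s_z);L^2_w)$, and $(w,\partial_sw)$ is a Pohozaev pair for a.e.\ $s$.
\item $E(w(s))$ agrees a.e.\ with a right continuous function $E_z(s)$ such that
\[E_z(s_2)+\int_{s_1}^{s_2}\|\partial_sw\|^2\le E_z(s_1)\qquad\text{for }s_1<s_2<s_z.\]
\item If $T\le0$, then $\|w(s)\|^{p+1}\le mE_z(s)$ for all $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Testing \eqref{F} with $u\eta^2$ shows that $|\nabla u|^2$ obeys a bound of the form \eqref{poly}. By \eqref{lei}, so does $|\partial_tu|^2$. Hence test functions with Gaussian decay are admissible.

Put $R=\partial_sw$. In self-similar variables, \eqref{stat} with the field $y\rho$ and \eqref{RF} tested with $hw\rho$ give, for a.e.\ $s$,
\begin{align*}
\langle R,y\cdot\nabla w\rangle&=-\frac12\int h\Big(\frac{|\nabla w|^2}2+\frac{\beta w^2}2-\frac{|w|^{p+1}}{p+1}\Big)\rho-\|\nabla w\|^2,\\
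\langle R,hw\rangle&=\int h\Big(|w|^{p+1}-|\nabla w|^2-\frac{(p+1)\beta}2w^2\Big)\rho .
\end{align*}
Multiplying by $-2m$ and $2\beta$ and adding gives \eqref{poh}.

Next use \eqref{lei} with the weight $(T-t)^{m/2}G_z$, together with the first identity above. In the sense of distributions,
\begin{align*}
\frac d{ds}\int\Big(\frac{|\nabla w|^2}2-\frac{|w|^{p+1}}{p+1}\Big)\rho
&\le\beta\big(\|w\|_{p+1}^{p+1}-\|\nabla w\|^2\big)-\|R+\beta w\|^2\\
&=-\|R\|^2-\beta\langle R,w\rangle .
\end{align*}
This is (2). Finally, \eqref{neh} and H\"older's inequality give
\[\frac12\frac d{ds}\|w\|^2\ge\frac2m\big(\|w\|^{p+1}-mE_z\big).\]
As $E_z$ is nonincreasing, $\|w\|$ blows up at a finite $s$ once the right side is positive. This is impossible if $T\le0$.
\end{proof}

\begin{lem}[Change of base point]\label{base}
Let $\Gamma\ge0$ obey a bound of the form \eqref{poly} in place of $|u|^{p+1}$, and let $z,z'\in\R^{n+1}$. For every $N$, as $\tau\to\infty$,
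\begin{equation}\label{change}
\int_{-3\tau}^{-\tau}\!\int\Gamma G_{z'}=(1+o(1))\int_{-3\tau}^{-\tau}\!\int\Gamma G_z+O(\tau^{-N}).
\end{equation}
In the setting of Lemma \ref{mono}, if $E_z(-\infty)<\infty$ for one $z\in\R^n\times(-\infty,0]$, then $E_{z'}(-\infty)=\Ent(u)$ for all $z'\in\R^{n+1}$.
\end{lem}

\begin{proof}
On $|x|\le\tau^{2/3}$ we have $G_{z'}/G_z\to1$ uniformly. Elsewhere both kernels are at most $e^{-|x|^2/(16\tau)}$. This proves \eqref{change}.

Suppose $E_z(-\infty)<\infty$. By Lemma \ref{mono} and \eqref{neh}, each of the three terms of $E(w_z)$ has bounded mean over $t\in(-3\tau,-\tau)$. Applying \eqref{change} to each term, we see that the means of $E(w_z)$ and $E(w_{z'})$ differ by $o(1)$. Both are monotone, so they have the same limit. By monotonicity this common limit is $\Ent(u)$.
\end{proof}

\begin{lem}[Blow-down and blow-up limits]\label{limit}
In the setting of Lemma \ref{mono}, let $T\le0$ and $s_k\to\pm\infty$. Suppose $E_z(\pm\infty)$ is finite and $w(\cdot,s_k+\cdot)\to W$ in $L^{p+1}_{loc}(\R^{n+1})$. Then $W$ is independent of $s$ and solves \eqref{SS}, $w(s_k)\to W$ in $L^2_w$, and $E(W)=E_z(\pm\infty)$.
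\end{lem}

\begin{proof}
The integral of $\|\partial_sw\|^2$ over $s_k+J$ tends to $0$ for each bounded interval $J$, and that of $K(w)$ is bounded. So $W$ is a steady solution in $H^1_w$. Test the equation for $w(\cdot,s_k+\cdot)-W$ with a cut-off of this function. It follows that the gradients converge in $L^2_{loc}(\R^{n+1})$.

Hence there are $\sigma_k\in[s_k,s_k+1]$ with $w(\sigma_k)\to W$ in $H^1_{loc}$ and $\|\partial_sw(\sigma_k)\|\to0$. Here and below, such times are chosen outside the null sets of Lemma \ref{mono}. By \eqref{neh} and \eqref{tight}, $|y|w(\sigma_k)$ and $|y|\nabla w(\sigma_k)$ are bounded in $L^2_w$. Thus $w(\sigma_k)\to W$ in $H^1_w$. Now use \eqref{neh} and $\|w(s_k)-w(\sigma_k)\|\to0$.
\end{proof}

\begin{rmk}\label{forward}
Lemma \ref{mono}, and Lemma \ref{limit} for $s_k\to+\infty$, do not use the far past. They also hold for classical solutions on a finite time interval that are bounded on its compact subintervals. Also, \eqref{poh} holds by integration by parts for any $w$ bounded in $C^2(\R^n)$, with $R=Lw+f(w)$.
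\end{rmk}

\section{Rigidity of the constant solutions}\label{s4}

Set $g(a)=f(\kappa+a)$ and $\Phi(a)=\int_0^ag$, so that $g(a)=a+O(a^2)$ near $0$. For $\phi\in H^1_w\cap L^{p+1}_w$ write
\begin{gather*}
[\phi]=\|\phi\|^2+\|\nabla\phi\|^2+\|\phi\|_{p+1}^{p+1},\\
D(\phi)=E(\kappa)-E(\kappa+\phi)=\int\Phi(\phi)\rho-\tfrac12\|\nabla\phi\|^2 .
\end{gather*}
If $L\phi+g(\phi)=R\in L^2_w$, then for every $\theta\in\R$,
\begin{equation}\label{theta}
\langle R,\phi\rangle=\theta D(\phi)+\Big(\frac\theta2-1\Big)\|\nabla\phi\|^2+\int\big(\phi g(\phi)-\theta\Phi(\phi)\big)\rho .
\end{equation}
Take $\theta=\frac{p+3}2\in(2,p+1)$. Then $ag(a)-\theta\Phi(a)\ge c|a|^{p+1}-Ca^2$ on $\R$. So there are $c,C_0>0$, depending only on $p$, with
\begin{equation}\label{key}
\theta D(\phi)+c[\phi]\le\langle R,\phi\rangle+C_0\|\phi\|^2 .
\end{equation}

\begin{lem}[Linearization]\label{lin}
Let $J$ be a compact interval, and let $\kappa+\phi_k$ be weak solutions of \eqref{RF} on $J$ with $D(\phi_k)\ge0$ a.e. Suppose $0<\delta_k\to0$ and
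\begin{equation}\label{linbound}
\int_J\big([\phi_k]+\|\partial_s\phi_k\|^2\big)\le C\delta_k^2 .
\end{equation}
Then a subsequence of $\psi_k=\phi_k/\delta_k$ converges in $C(J;L^2_w)$ to a solution $\psi$ of $\partial_s\psi=(L+1)\psi$, and $\|\psi(s)\|$ is nondecreasing.

If $\psi$ is independent of $s$, then $\psi=Q_A$ for some $A$, $\psi_k\to\psi$ strongly in $L^2(J;H^1_w)$, and $\int_JD(\phi_k)=o(\delta_k^2)$.
\end{lem}

\begin{proof}
The $\psi_k$ are bounded in $L^2(J;H^1_w)\cap H^1(J;L^2_w)$, which embeds compactly in $C(J;L^2_w)$. Since $|g(a)-a|\le C(a^2+|a|^{p+1})$, the function $\delta_k^{-1}(g(\phi_k)-\phi_k)$ is $O(\delta_k)$ in $L^1(J;L^1_w)$. So the limit solves the linear equation.

Let $\omega(a)=\min\{1,|a|+|a|^{p-1}\}$. Comparing the behavior at $0$ and at infinity gives
\begin{align*}
ag(a)-2\Phi(a)&\ge c|a|^{p+1}-C\omega(a)a^2,\\
|2\Phi(a)-a^2|&\le C\big(\omega(a)a^2+|a|^{p+1}\big).
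\end{align*}
We have $\int_J\int\omega(\phi_k)\psi_k^2\rho\to0$, because $\psi_k$ converges in $L^2$ and $\omega(\phi_k)\le1$ tends to $0$ in measure. So \eqref{theta} with $\theta=2$ gives, for $s_1<s_2$ in $J$,
\[\tfrac12\|\psi(s_2)\|^2-\tfrac12\|\psi(s_1)\|^2\ge\limsup_{k\to\infty}\delta_k^{-2}\int_{s_1}^{s_2}\big(2D(\phi_k)+c\|\phi_k\|_{p+1}^{p+1}\big)\ge0 .\]
If $\psi$ is independent of $s$, then $\psi=Q_A$, and both $\int_JD(\phi_k)$ and $\int_J\|\phi_k\|_{p+1}^{p+1}$ are $o(\delta_k^2)$. Therefore
\[\int_J\|\nabla\psi_k\|^2=\frac2{\delta_k^2}\int_J\Big(\int\Phi(\phi_k)\rho-D(\phi_k)\Big)\to\int_J\|\psi\|^2=\int_J\|\nabla\psi\|^2 ,\]
which gives the strong convergence.
\end{proof}

The next result plays the role of \cite[Theorem 5.1]{WWW2}. It allows loss of energy in the limit.

\begin{prop}\label{isol}
There is $\eps_1=\eps_1(n,p)\in(0,\kappa)$ such that the following holds. If $(w_k,R_k)$ are Pohozaev pairs with
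\[\|R_k\|\to0,\qquad\limsup_{k\to\infty}E(w_k)\le E(\kappa),\qquad\|w_k-\kappa\|\le\eps_1,\]
then $\|w_k-\kappa\|\to0$.
\end{prop}

\begin{proof}
By \eqref{neh}, $w_k$ is bounded in $H^1_w\cap L^{p+1}_w$. Any subsequence has a further subsequence converging weakly there, and strongly in $L^2_w$, to a weak solution $W$ of \eqref{SS}. We may assume that $\|\nabla w_k\|^2\to\|\nabla W\|^2+\nu$ with $\nu\ge0$. By \eqref{neh}, $E(W)+\nu/m\le E(\kappa)$. By \eqref{poh2} and lower semicontinuity,
\[\int(|y|^2+2m)|\nabla W|^2\rho\le2n(\|\nabla W\|^2+\nu).\]
Thus $\phi=W-\kappa$ satisfies
\begin{equation}\label{star}
D(\phi)\ge0,\qquad\int(h+2m)|\nabla\phi|^2\rho\le2nm\,D(\phi).
\end{equation}

It remains to show that $\kappa$ is isolated in $L^2_w$ among the weak solutions of \eqref{SS} in $H^1_w\cap L^{p+1}_w$ that satisfy \eqref{star}. Suppose $\kappa+\phi_j$ are such solutions and $0<\delta_j=\|\phi_j\|\to0$. By \eqref{key}, $[\phi_j]\le C\delta_j^2$. By Lemma \ref{lin}, along a subsequence $\phi_j/\delta_j\to Q_A\ne0$ in $H^1_w$ and $D(\phi_j)=o(\delta_j^2)$. Since $h$ is bounded below, \eqref{star}, Fatou's lemma and \eqref{QA} give
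\[(4+2m)\|\nabla Q_A\|^2=\int(h+2m)|\nabla Q_A|^2\rho\le0 .\]
This is a contradiction.
\end{proof}

\begin{coro}\label{trap}
For each $d\in(0,\eps_1/2]$ there is $\eta>0$ with the following property. Let $J$ be a half line and $w\in H^1_{loc}(J;L^2_w)$. Suppose that $(w(s),R(s))$ is a Pohozaev pair with $E(w(s))\le E(\kappa)+\eta$ for a.e.\ $s\in J$, and that
\[\int_J(\|\partial_sw\|^2+\|R\|^2)\le\eta .\]
If $\|w(s)-\kappa\|\le\eps_1-d$ for one $s\in J$, then $\|w(s)-\kappa\|<d$ for all $s\in J$.
\end{coro}

\begin{proof}
Otherwise, by continuity in $s$, there are examples $w_k$ with $\eta=1/k$ and times $s_k$ such that $d\le\|w_k(s_k)-\kappa\|\le\eps_1-d$. Choose $\sigma_k$ within distance $1$ of $s_k$, outside the null set, with $\|R_k(\sigma_k)\|\to0$. Since $\|w_k(\sigma_k)-w_k(s_k)\|\le k^{-1/2}$, this contradicts Proposition \ref{isol}.
\end{proof}

\section{A conditional Liouville theorem}\label{s5}

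Both main theorems will be reduced to the following statement.

\begin{prop}\label{core}
Let $u$ be an ancient solution of polynomial growth with $\Ent(u)\le E(\kappa)$. If $\liminf_{s\to-\infty}\|w_z(s)-\kappa\|<\eps_1$ for some $z$, then $u\equiv\kappa(T-t)^{-\beta}$ for some $T\ge0$.
\end{prop}

In this section $u$ satisfies these hypotheses. For an arbitrary base point $z\in\R^{n+1}$, possibly with positive time coordinate, put
\[w=w_z,\quad\phi=w-\kappa,\quad X(s)=\|\phi(s)\|,\quad D(s)=E(\kappa)-E_z(s).\]
By Lemmas \ref{mono} and \ref{base},
\begin{equation}\label{diss}
\int_{-\infty}^s\|\partial_s\phi\|^2\le D(s)\qquad\text{for }s<s_z .
\end{equation}

\begin{lem}[Uniqueness of the blow-down limit]
For every $z$, $X(s)\to0$ as $s\to-\infty$.
\end{lem}

\begin{proof}
For the point $z$ in the hypothesis, apply Corollary \ref{trap} on $(-\infty,S)$, with $d$ arbitrarily small and $-S$ large. Then \eqref{change} gives $\liminf_{s\to-\infty}X=0$ for any other base point, and the same argument applies to it.
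\end{proof}

\begin{lem}[Doubling]\label{doub}
Either $X\equiv0$ or $X>0$ on $(-\infty,s_z)$. For $s,s'<s_z-1$,
\begin{equation}\label{doubling}
D(s)\le CX(s)^2,\qquad X(s')\le Ce^{C|s-s'|}X(s).
\end{equation}
For each compact interval $J$ and all sufficiently negative $s$,
\begin{equation}\label{control}
\int_{s+J}\big([\phi]+\|\partial_s\phi\|^2\big)\le C_JX(s)^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $0<\ell\le1$ and $s_0+\ell<s_z$, and suppose $D(s_0)>0$. For $s\ge s_0$ set
\[H=D(s_0)+\int_{s_0}^s\|\partial_s\phi\|^2,\qquad Z=\frac{X^2}H,\qquad q=\frac{\langle\partial_s\phi,\phi\rangle}H .\]
Since $H\le D$, \eqref{key} gives $q\ge\theta-C_0Z$ a.e. By the Cauchy--Schwarz inequality,
\[Z'=2q-\frac{X^2\|\partial_s\phi\|^2}{H^2}\le2q-q^2 .\]
Where $Z\le\frac{\theta-2}{2C_0}$ we have $q\ge1+\theta/2$, and so $Z'\le1-\theta^2/4<0$. But $Z\ge0$ on $[s_0,s_0+\ell]$. Hence $Z(s_0)\ge c\ell$, that is, $D(s_0)\le C\ell^{-1}X(s_0)^2$. This also holds if $D(s_0)=0$.

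If $s_1<s_2$ and $s_2+\ell<s_z$, then by \eqref{diss}
\[|X(s_2)-X(s_1)|\le\sqrt{(s_2-s_1)D(s_2)}\le C\sqrt{(s_2-s_1)/\ell}\;X(s_2).\]
So $\frac12X(s_2)\le X(s_1)\le\frac32X(s_2)$ when $s_2-s_1\le c\ell$. Iterating gives the dichotomy and \eqref{doubling}. For \eqref{control}, integrate \eqref{key} and use \eqref{diss} and \eqref{doubling}.
\end{proof}

\begin{lem}\label{modes}
Suppose $X>0$. Every sequence $s_k\to-\infty$ has a subsequence along which $\phi(s_k+\cdot)/X(s_k)$ converges in $C_{loc}(\R;L^2_w)$ to
\begin{equation}\label{psi}
\psi=ae^s+e^{s/2}\,b\cdot y+Q_A(y),\qquad\|\psi(0)\|=1,
\end{equation}
with $a\in\R$, $b\in\R^n$ and $A$ symmetric. For every such limit, $\tr A\ge0$.
\end{lem}

\begin{proof}
By \eqref{control}, Lemma \ref{lin} applies on every compact interval. The component of $\psi$ of degree $j$ is proportional to $e^{(1-j/2)s}$. Since $\|\psi\|$ is nondecreasing on $\R$, the components with $j\ge3$ vanish. This gives \eqref{psi}.

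Let $P(s)=\int hw^2\rho$. By \eqref{poh} and Young's inequality,
\begin{equation}\label{Pprime}
\beta P'\ge\mathcal Q(\phi)-C\|\partial_s\phi\|^2,\qquad
\mathcal Q(\phi)=\int\Big(\frac{n|y|^2}{n+2}-2n+2m\Big)|\nabla\phi|^2\rho .
\end{equation}

\textbf{Claim.} There is $C_1$ such that $\int_s^{s+1}(\mathcal Q(\phi)+C_1\|\partial_s\phi\|^2)\ge0$ for all sufficiently negative $s$.

If not, the integral is negative with $C_1=k$ at some $\sigma_k\to-\infty$. Since $\mathcal Q(\phi)\ge-2n\|\nabla\phi\|^2$, \eqref{control} gives $\int_{\sigma_k}^{\sigma_k+1}\|\partial_s\phi\|^2\le CX(\sigma_k)^2/k$. So a limit of $\phi(\sigma_k+\cdot)/X(\sigma_k)$ on $[0,1]$ is independent of $s$. By Lemma \ref{lin} it is some $Q_B\ne0$, and the convergence is strong in $L^2(0,1;H^1_w)$. Fatou's lemma gives $\mathcal Q(Q_B)\le0$. But $\mathcal Q(Q_B)=2m\|\nabla Q_B\|^2>0$ by \eqref{QA}. The claim follows.

By the claim, \eqref{Pprime} and \eqref{diss}, we have $P(\sigma)\ge P(\sigma-j)-CD(\sigma)$ for all sufficiently negative $\sigma$ and all $j\in\mathbb N$. Also $P=2\kappa\langle\phi,h\rangle+\int h\phi^2\rho$, so by \eqref{control}
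\[\int_s^{s+1}P=2\kappa\int_s^{s+1}\langle\phi,h\rangle+O(X(s)^2).\]
This tends to $0$ as $s\to-\infty$. Integrate the previous inequality over $\sigma\in[s,s+1]$ and let $j\to\infty$. With \eqref{doubling}, we get $\int_s^{s+1}\langle\phi,h\rangle\ge-CX(s)^2$. Taking $s=s_k$ and dividing by $X(s_k)$ gives $8\tr A\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Let $\mathcal N=g(\phi)-\phi$, so that $\partial_s\phi=(L+1)\phi+\mathcal N$. Both $|\mathcal N|$ and $|\mathcal N|^{(p+1)/p}$ are at most $C(\phi^2+|\phi|^{p+1})$. By \eqref{control}, for any base point and sufficiently negative $s$,
\begin{equation}\label{N}
\int_s^{s+1}\|\mathcal N\|_1\le CX(s)^2,\qquad\int_s^{s+1}\|\mathcal N\|_{\frac{p+1}p}\le CX(s)^{1+\alpha},
\end{equation}
where $\alpha=\frac{p-1}{p+1}$.

\textbf{Step 1. The constant mode dominates.} Take $z=(0,0)$. If $X\equiv0$ we are done, so let $X>0$. For $\xi\in\R^n$, the function $w(\cdot+\xi,s)$ equals $w_{z'}(s)$ with $z'=(e^{-s/2}\xi,0)$. By Lemma \ref{mono}(3) its norm is at most $\kappa$. Hence
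\[\int\phi(y+\xi,s)\rho(y)\,dy\le0 .\]
The left side is a continuous linear functional on $L^2_w$. So every limit \eqref{psi} satisfies $a+b\cdot\xi+A\xi\cdot\xi\le0$ for all $\xi$. Thus $A\le0$, and $\tr A\ge0$ forces $A=0$. Then $b=0$ and $a=-1$. Consequently, as $s\to-\infty$,
\begin{equation}\label{dominate}
\frac{\phi(s)}{X(s)}\to-1\ \text{ in }L^2_w,\qquad\frac{X(s+1)}{X(s)}\to e .
\end{equation}

\textbf{Step 2. Choice of $T$.} By \eqref{dominate}, $X(s)\le Ce^{3s/4}$ for $s\le0$. The mean $\bar\phi=\int\phi\rho\le0$ satisfies $(e^{-s}\bar\phi)'=e^{-s}\int\mathcal N\rho$, and this is integrable at $-\infty$ by \eqref{N}. So $e^{-s}\bar\phi\to-\beta\kappa T$ for some $T\ge0$. By \eqref{dominate} again,
\[\|w(s)-\kappa(1+Te^s)^{-\beta}\|=o(e^s).\]
In other words, $\Gamma=|u-\kappa(T-t)^{-\beta}|^2$ satisfies $\int\Gamma G_{(0,0)}\,dx=o(|t|^{-2\beta-2})$.

\textbf{Step 3. Conclusion.} Now let $\phi$ and $X$ refer to $z=(0,T)$. By Step 2, \eqref{change} and \eqref{doubling}, $X(s)=o(e^s)$. Suppose $X>0$. Let $Y(s)$ be the norm of the projection of $\phi(s)$ on polynomials of degree at most $2$. By Lemma \ref{modes}, $Y/X\to1$. The largest eigenvalue of $L+1$ is $1$, so Duhamel's formula and \eqref{N} give, for sufficiently negative $s$,
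\[Y(s+1)\le eY(s)+CX(s)^{1+\alpha}\le e(1+Ce^{\alpha s})Y(s).\]
Iterating, $Y(s)\le Ce^jY(s-j)$ with $C$ independent of $j$. The right side tends to $0$ as $j\to\infty$, which contradicts $Y(s)>0$. By Lemma \ref{doub}, $X\equiv0$ on $(-\infty,s_z)$. This says that $u=\kappa(T-t)^{-\beta}$ for all $t<0$.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{s6}

Let $w=w_{(0,0)}$ and $E_0=E_{(0,0)}$. If time translates of $w$ converge to $\kappa$ in $L^{p+1}$ on a cylinder, then their gradients tend to $0$ in $L^2$ on smaller cylinders. This follows by testing \eqref{RF} with a cut-off of $w-\kappa$.

\begin{proof}[Proof under assumption \ref{A}]
Let $B=B_{\sqrt{2n}}$. Since $\int_{-\infty}^0\|\partial_sw\|^2<\infty$, there are $\sigma_k\to-\infty$ such that the Pohozaev pairs $(w_k,R_k)=(w(\sigma_k),\partial_sw(\sigma_k))$ satisfy $\|R_k\|\to0$ and $w_k\to\kappa$ in $H^1(B)$. By Lemma \ref{mono}(3) and \eqref{neh}, $w_k$ is bounded in $H^1_w\cap L^{p+1}_w$. Since $h\ge0$ outside $B$, \eqref{poh2} gives
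\[2m\|\nabla w_k\|^2\le2n\int_B|\nabla w_k|^2\rho+o(1)\to0 .\]
By the Gaussian Poincar\'e inequality, $w_k\to\kappa$ in $H^1_w$. By \eqref{neh} and Lemma \ref{base}, $\Ent(u)=E(\kappa)$. Now apply Proposition \ref{core}.
\end{proof}

\begin{proof}[Proof under assumption \ref{B}]
By part \ref{A} and Lemma \ref{base}, it suffices to show that $E_0(-\infty)<\infty$. Suppose not. Polynomial growth and monotonicity give $E_0(s)\le Ce^{N|s|}$ for $s\le0$ and some $N$. So there are $s_k\to-\infty$ with
\[E_0(s_k)\le e^{N+1}\Lambda_k,\qquad\Lambda_k:=E_0(s_k+1)\to\infty .\]
By \ref{B}, there are $r_k\to\infty$ with $\int_{s_k}^{s_k+1}\int_{B_{r_k}}|\nabla w|^2\rho\le1$. At a suitable time in $[s_k,s_k+1]$ we obtain a Pohozaev pair $(w_k,R_k)$ with
\[\Lambda_k\le E(w_k)\le C\Lambda_k,\qquad\|R_k\|^2\le C\Lambda_k,\qquad\int_{B_{r_k}}|\nabla w_k|^2\rho\le3 .\]
By Lemma \ref{mono}(3), $\|w_k\|^2=o(\Lambda_k)$. So \eqref{neh} gives $c\Lambda_k\le\|\nabla w_k\|^2\le C\Lambda_k$ and $\|w_k\|_{p+1}^{p+1}\le C\Lambda_k$. By \eqref{tight},
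\[c\Lambda_k\le\|\nabla w_k\|^2\le3+r_k^{-2}\||y|\nabla w_k\|^2\le3+Cr_k^{-2}\Lambda_k .\]
This is false for large $k$.
\end{proof}

\section{Monotone families of solutions}\label{s7}

Let $I$ be an open interval and $t_0<t_1\le\infty$. For $\mu\in I$, let $v_\mu$ be a maximal classical solution on $\R^n\times(t_0,T(\mu))$, with bounded initial value, of
\[\partial_tv-\Delta v=|v|^{p-1}v+b_\mu(v),\]
where $b_\mu$ is smooth and $|b_\mu(v)|\le1+|v|$. We call this a \emph{monotone family} if for each $t\in(t_0,t_1)$ the set $I_t=\{\mu:T(\mu)>t\}$ is an open interval, on which $v_\mu(x,t)$ is $C^1$ in $\mu$ and
\begin{equation}\label{mu}
\partial_\mu v_\mu(x,t)\ge\gamma(t)|v_\mu(x,t)|^p .
\end{equation}
Here $\gamma$ is a positive nondecreasing function on $(t_0,t_1)$. If $\mu\in(\mu_1,\mu_2)\subset I_t$, then integrating \eqref{mu} gives
\begin{equation}\label{twosided}
-\kappa\big(\gamma(t)(\mu-\mu_1)\big)^{-\beta}\le v_\mu(x,t)\le\kappa\big(\gamma(t)(\mu_2-\mu)\big)^{-\beta}.
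\end{equation}

\begin{prop}\label{family}
In a monotone family, the following hold for almost every $\mu$ with $T=T(\mu)<t_1$.
\begin{enumerate}
\item $|v_\mu|\le C(T-t)^{-\beta}$ for $t$ near $T$.
\item Let $x_k\in\R^n$ and $\lambda_k\to0$. If
\[V_k(x,t)=\lambda_k^{2\beta}v_\mu(x_k+\lambda_kx,\,T+\lambda_k^2t)\]
converges locally uniformly to $U=(-t)^{-\beta}W(x/\sqrt{-t})$, then $W$ is constant.
\item There are such sequences with $W=\kappa$ or $W=-\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
The superlevel sets of $\min\{T(\cdot),t_1\}$ are intervals. So this function is monotone on each side of some point, and it is differentiable almost everywhere. Fix a point $\mu$ of differentiability near which it is monotone and less than $t_1$. Replacing $v_\mu$ by $-v_{-\mu}$ if necessary, we may assume it is nonincreasing there. Then there are $\delta,\Lambda>0$ such that
\[\Big(\mu-\delta,\ \mu+\frac{2(T-t)}\Lambda\Big)\subset I_t\qquad\text{for }t<T\text{ close to }T.\]
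For these $t$, \eqref{twosided} gives
\begin{equation}\label{typeI}
-C\le v_{\mu'}(x,t)\le C(T-t)^{-\beta}\qquad\text{whenever }\mu\le\mu'\le\mu+\frac{T-t}\Lambda .
\end{equation}
This proves (1).

In (2), \eqref{typeI} shows that $W$ is a bounded nonnegative solution of \eqref{SS}. By the strong maximum principle we may assume $W>0$. Let $\mu_k=\mu+\lambda_k^2/\Lambda$, and define $\widetilde V_k$ like $V_k$, with $v_{\mu_k}$ in place of $v_\mu$ and the same $T$. For $t\le-1$, \eqref{typeI} applies to $\mu_k$. Since $|v_{\mu'}|\ge(v_\mu)_+$ for $\mu'\ge\mu$, and $2\beta+2=2\beta p$, \eqref{mu} gives
\[\widetilde V_k-V_k\ge c\,(V_k)_+^p\]
with $c>0$ independent of $k$. By parabolic estimates, a subsequence of $\widetilde V_k$ converges for $t<-1$ to a solution $\widetilde U$ of \eqref{F} with
\[U+cU^p\le\widetilde U\le C(-t)^{-\beta}.\]

Let $\widetilde w$ be the self-similar transform of $\widetilde U$ at the origin, and let $\zeta=e^{-s}(\widetilde w-W)$ for $s<0$. By convexity of $a\mapsto a^p$, and since $\beta+1=p\beta$,
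\[\zeta\ge cW^p,\qquad\partial_s\zeta\ge L\zeta+p(W^{p-1}-\beta)\zeta .\]
On the other hand, \eqref{SS} gives
\[L(W^p)+p(W^{p-1}-\beta)W^p=p(p-1)W^{p-2}|\nabla W|^2 .\]
The functions $\zeta$, $W^p$ and their gradients are bounded in $y$, locally uniformly in $s$. So we may test the inequality for $\zeta$ with cut-offs of $W^p\rho$ and pass to the limit:
\[\frac d{ds}\langle\zeta,W^p\rangle\ge c\,p(p-1)\int W^{2p-2}|\nabla W|^2\rho\qquad\text{on }(-\infty,0).\]
The right side is independent of $s$, and $\langle\zeta,W^p\rangle\ge0$ for all $s<0$. Hence the right side is zero and $W$ is constant.

For (3), comparison with the ODE $a'=a^p+a+1$ shows that $\sup_x|v_\mu(x,t)|\ge c(T-t)^{-\beta}$ near $T$. So we can choose $x_k$ and $\lambda_k\to0$ with $|V_k(0,-1)|\ge c/2$. By (1), a subsequence converges to an ancient solution $V\not\equiv0$ of \eqref{F} with $|V|\le C(-t)^{-\beta}$. Its entropy is finite by gradient estimates, and positive by Lemma \ref{mono}(3). By Lemmas \ref{base} and \ref{limit}, $V$ has a self-similar blow-down limit with profile $W\ne0$. By a diagonal argument, this limit is itself of the form in (2). So $W=\pm\kappa$.
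\end{proof}

\section{Proof of Theorem \ref{main2}}\label{s8}

We first treat bounded solutions, without a gap.

\begin{prop}\label{bounded}
Let $u\not\equiv0$ be an ancient solution which is bounded on $\R^n\times(-\infty,-\delta)$ for each $\delta>0$. If $\Ent(u)\le E(\kappa)$, then $u\equiv\pm\kappa(T-t)^{-\beta}$ for some $T\ge0$.
\end{prop}

\begin{proof}
By Proposition \ref{core}, it suffices to find a base point $z$ and a sign with $\liminf_{s\to-\infty}\|w_z(s)\mp\kappa\|<\eps_1$. This property is invariant under translations and scalings of $u$. After a translation we may therefore assume that $u$ is defined and bounded up to a positive time, and that $u(0,0)\ne0$.

\textbf{Step 1. A monotone family.} Write $\langle v\rangle=\sqrt{1+v^2}$. Given $\lambda>0$, let $v_\mu$ solve
\[\partial_tv-\Delta v=|v|^{p-1}v+\mu\langle v\rangle\quad\text{for }t>-1,\qquad v(\cdot,-1)=u_\lambda(\cdot,-1).\]
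The sets $I_t$ are open intervals by continuous dependence and comparison. Let
\[\mathcal M=\partial_t-\Delta-p|v|^{p-1}-\mu v/\langle v\rangle .\]
Then $\mathcal M\,\partial_\mu v=\langle v\rangle$, and $\partial_\mu v=0$ at $t=-1$. By Kato's inequality, in the sense of distributions,
\[\mathcal M|v|\le-(p-1)|v|^p+2|\mu|\langle v\rangle,\qquad\mathcal M|v|^p\le3p|\mu|(1+|v|^p).\]
Let $\sigma=t+1\in(0,2)$. If $|\mu|<\mu_0$, with $\mu_0=\mu_0(p)<1$ small, it follows that
\begin{align*}
\mathcal M\Big(\sigma|v|+\frac{p-1}4\sigma^2|v|^p\Big)
&\le(1+4|\mu|)\langle v\rangle-\frac{p-1}2\sigma|v|^p+C|\mu|\sigma(1+|v|^p)\\
&\le2\langle v\rangle .
\end{align*}
By the maximum principle, \eqref{mu} holds for $-1<t<1$ with $\gamma(t)=\frac{p-1}8(t+1)^2$. Neither $\mu_0$ nor $\gamma$ depends on $\lambda$.

\textbf{Step 2. A small force causes ODE blow-up.} For large $j\in\mathbb N$, choose $\lambda=\lambda_j$ so that $|u_\lambda(0,0)|>\kappa(\gamma(0)/j)^{-\beta}$. We have $v_0=u_\lambda$ and $0\in I_0$. By \eqref{twosided}, $I_0$ does not contain $(-1/j,1/j)$. So it misses $(1/j,2/j)$ or $(-2/j,-1/j)$. Pick $\mu_j$ in the missed interval such that Proposition \ref{family} applies, and put $T_j=T(\mu_j)\in(-1,0]$.

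Extend $v_{\mu_j}$ by $u_{\lambda_j}$ for $t<-1$. By Proposition \ref{family}(1), (3) and gradient estimates, there are a point $x_j$, a large $S_j$ and a sign such that the self-similar transform $w_j$ of this function at $(x_j,T_j)$ satisfies
\begin{equation}\label{end}
\|w_j(S_j)\mp\kappa\|\le1/j,\qquad E(w_j(S_j))\ge E(\kappa)-1/j .
\end{equation}

\textbf{Step 3. Going back in time.} We have $\partial_sw_j=Lw_j+f(w_j)+F_j$. Let $\sigma_j=-\log(T_j+1)\ge0$. Then $F_j=0$ for $s<\sigma_j$, and $|F_j|\le|\mu_j|e^{-s}(1+|w_j|)$ for $s>\sigma_j$. Since $\frac d{ds}E(w_j)=-\langle\partial_sw_j-F_j,\partial_sw_j\rangle$,
\begin{equation}\label{forced}
E(w_j(s))+\frac12\int_{-\infty}^s\|\partial_sw_j\|^2\le E(\kappa)+\frac12\int_{-\infty}^s\|F_j\|^2 .
\end{equation}
Let $\mathcal I_j=\int_{-\infty}^{S_j}\|\partial_sw_j\|^2<\infty$. By Lemma \ref{mono}(3) for $u_{\lambda_j}$, $\|w_j(\sigma_j)\|\le\kappa$. So $\|w_j(s)\|\le\kappa+\sqrt{s\,\mathcal I_j}$ on $[\sigma_j,S_j]$, and
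\[\int_{-\infty}^{S_j}\|F_j\|^2\le Cj^{-2}(1+\mathcal I_j).\]
With \eqref{end} and \eqref{forced} this gives $\mathcal I_j\le2/j+Cj^{-2}(1+\mathcal I_j)$. Therefore
\[\int_{-\infty}^{S_j}\big(\|\partial_sw_j\|^2+\|F_j\|^2\big)\to0,\qquad\sup_{s\le S_j}E(w_j(s))\le E(\kappa)+o(1).\]
By Remark \ref{forward}, $(w_j,\partial_sw_j-F_j)$ is a Pohozaev pair for a.e.\ $s$. For large $j$, Corollary \ref{trap} and \eqref{end} give $\|w_j(s)\mp\kappa\|<\eps_1/2$ for all $s\le S_j$. For $s<\sigma_j$, $w_j$ is a self-similar transform of $u_{\lambda_j}$, so we have found the required base point.
\end{proof}

\begin{lem}[Local Type I bound]\label{local}
There are $\eps_2,C_*>0$, depending only on $n$ and $p$, with the following property. Let $u$ be a classical solution in $\R^n\times(-2,0)$. Assume it is the restriction of an ancient solution of polynomial growth, or is bounded on compact time intervals. If $E_z(s)\le E(\kappa)+\eps_2$ for all $z\in Q_1^-$ and $s>0$, then $|u|\le C_*(-t)^{-\beta}$ in $Q_{1/2}^-$.
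\end{lem}

\begin{proof}
Otherwise there are solutions $u_k$ satisfying the hypothesis with $\eps_2=1/k$, and points $(x_k,t_k)\in Q^-_{1/2}$, such that
\[A_k:=\tfrac18\sqrt{-t_k}\,M_k(x_k,t_k)\to\infty,\qquad M_k=|u_k|^{(p-1)/2}.\]
We use the doubling argument of \cite{PQS} with the parabolic distance. Start at $(x_k,t_k)$. While possible, move from the current point $z$ to a point within distance $A_k/M_k(z)$ where $M_k>2M_k(z)$. All these balls lie within distance $\frac14\sqrt{-t_k}$ of $(x_k,t_k)$, hence in a compact subset of $Q_1^-$. So the process stops at some $z_k$. Let $U_k$ be the rescaling of $u_k$ about $z_k$ at scale $1/M_k(z_k)$. A subsequence converges in $C^1_{loc}$ to a bounded solution $U$ of \eqref{F} on $\R^n\times\R$ with $|U(0,0)|=1$.

Fix $z=(x_0,T)$, $z'=(x_0,T+1)$ and a compact interval $J\subset(-\infty,T)$. For large $k$, the energies of $U_k$ based at $z$ and $z'$ are at most $E(\kappa)+1/k$ at times in $J$. By Lemma \ref{mono} and \eqref{neh},
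\[\int_J\int\big(|\nabla U_k|^2+U_k^2+|U_k|^{p+1}\big)G_{z'}\le C .\]
Since $G_z/G_{z'}\to0$ as $|x|\to\infty$, uniformly on $J$, the integral over $J$ of the energy based at $z$ passes to the limit. Hence every time translate of $U$ has entropy at most $E(\kappa)$. By Proposition \ref{bounded}, $U$ is a nonzero ODE solution that exists for all time. This is impossible.
\end{proof}

\begin{lem}\label{gap}
There is $\eps_0\in(0,\eps_2]$ such that every solution of \eqref{SS} with $|W|\le C_*$ and $E(W)\le E(\kappa)+\eps_0$ is constant.
\end{lem}

This is the energy gap of \cite{WWW1}. We include a short proof from the results above.

\begin{proof}
Suppose $W_j$ are nonconstant solutions with $|W_j|\le C_*$ and $E(W_j)\le E(\kappa)+1/j$. Their gradients are uniformly bounded, by parabolic estimates for the associated self-similar solutions. So a subsequence converges in $C^1_{loc}$ to a bounded solution $W$ with $E(W)\le E(\kappa)$. By Lemma \ref{base} and Proposition \ref{bounded}, $W\in\{0,\pm\kappa\}$.

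The functions $\psi_j=(W_j-W)/\|W_j-W\|$ solve $L\psi_j+c_j\psi_j=0$, where the $c_j$ are uniformly bounded and converge pointwise to $f'(W)$. So $\psi_j$ is bounded in $H^1_w$, and a subsequence converges in $L^2_w$ to some $\psi$ with $\|\psi\|=1$ and $L\psi+f'(W)\psi=0$. Moreover,
\[\|\nabla\psi_j\|^2=\int c_j\psi_j^2\rho\to f'(W)=\|\nabla\psi\|^2 .\]
Since $f'(0)<0$, we have $W=\pm\kappa$ and $f'(W)=1$. Thus $\psi_j\to\psi=Q_A$ in $H^1_w$. By \eqref{poh}, $\int(h+2m)|\nabla\psi_j|^2\rho=0$. Fatou's lemma and \eqref{QA} give $Q_A=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The solution $u(\cdot,t_0+\cdot)$ is classical. Applying Lemma \ref{local} to all its rescalings gives $|w_z|\le C_*$ for $z=(0,t_0)$. By parabolic estimates and Lemmas \ref{base} and \ref{limit}, there are $s_k\to-\infty$ such that $w_z(s_k)\to W$ in $L^2_w$, where $W$ solves \eqref{SS}, $|W|\le C_*$ and $E(W)=\Ent(u)$. By Lemma \ref{gap}, $W$ is constant.

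If $W=0$, then $\Ent(u)=0$, and $u\equiv0$ by Lemma \ref{mono}(3). If $W=\pm\kappa$, Proposition \ref{core} applies to $\pm u$.
\end{proof}

\section{Proofs of the applications}\label{s9}

We use Remark \ref{forward} throughout. At a fixed time before $T$, the energy of a solution of the Cauchy problem is continuous in the base point.

\begin{proof}[Proof of Theorem \ref{density}]
Suppose $\Theta(x_0)<E(\kappa)+\eps_0$. By continuity and monotonicity, the energies at all base points near $(x_0,T)$ are below $E(\kappa)+\eps_0$ from some time on. By Lemma \ref{local}, after rescaling, $|u|\le C_*(T-t)^{-\beta}$ near $(x_0,T)$. So each sequence $s_k\to+\infty$ has a subsequence along which $w_{(x_0,T)}(\cdot,s_k+\cdot)$ converges locally uniformly. By Lemmas \ref{limit} and \ref{gap}, the limit is a constant $W\in\{0,\pm\kappa\}$ with $E(W)=\Theta(x_0)$. By continuity of $w_{(x_0,T)}(0,s)$ in $s$, it does not depend on the sequence. If $W=\pm\kappa$, we are in case (2).

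If $W=0$, the energies based at $(x,T)$ are arbitrarily small for $(x,t)$ close to $(x_0,T)$. By Lemma \ref{mono}(3) and interior gradient estimates, $(T-t)^\beta|u(x,t)|\to0$ as $(x,t)\to(x_0,T)$. Giga and Kohn \cite[Theorem 2.1]{GK89} proved, for every $p>1$, that there is $\eps(n,p)>0$ such that $x_0$ is not a blow-up point if $|u|\le\eps(T-t)^{-\beta}$ in a backward cylinder at $(x_0,T)$. So we are in case (1).

Finally let $x_0\in\mathcal R^+$, and take $\eta$ from Corollary \ref{trap} with $d=\eps_1/2$. There is $S$ such that, for all $x$ near $x_0$,
\[\|w_{(x,T)}(S)-\kappa\|<d,\qquad E(w_{(x,T)}(S))<E(\kappa)+\min\{\eta/2,\eps_0\}.\]
If such an $x$ is a blow-up point, it is in case (2). Then $\int_S^\infty\|\partial_sw_{(x,T)}\|^2\le\eta/2$, and Corollary \ref{trap} gives $x\in\mathcal R^+$. The same argument applies to $\mathcal R^-$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{profiles}]
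In the first case, the self-similar solution with profile $W$ has entropy $E(W)$ by Lemma \ref{base}, and Theorem \ref{main2} applies. In the second case, $E(W)=\Theta(x)$ by Lemma \ref{limit}. As $W$ is not constant, $x$ is in case (3) of Theorem \ref{density}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $v_\mu$ have initial value $u_0+\mu\varphi$, with $\mu$ in a bounded open interval $I$. There is $\gamma>0$ such that $\varphi\ge\gamma|u_0+\mu\varphi|^p$ for all $\mu\in I$. The function $\partial_\mu v$ solves $\partial_t\zeta-\Delta\zeta=p|v|^{p-1}\zeta$ with initial value $\varphi$, and $|v|^p$ is a subsolution of this equation. So $\partial_\mu v\ge\gamma|v|^p$. By comparison and continuous dependence, $v_\mu$ is a monotone family.

By Proposition \ref{family}, for almost every $\mu$ with $T(\mu)<\infty$ the blow-up is of Type I. Hence tangent functions exist at every point, and by Lemma \ref{limit} and Proposition \ref{family}(2) they are constant. So $\Theta\le E(\kappa)$ everywhere, and Theorem \ref{density} completes the proof.
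\end{proof}

\appendix
\section{Proof of Proposition \ref{example}}

The example is a travelling wave. Let $V$ solve
\[V''+\eps V'+|V|^{p-1}V=0,\qquad V(0)=V_0>0,\quad V'(0)=0,\]
where $4pV_0^{p-1}<\eps^2$. The function $H=\frac12(V')^2+\frac1{p+1}|V|^{p+1}$ satisfies $-2\eps H\le H'\le0$. So $V$ exists on $\R$, it is bounded for $r\ge0$, and $|V(r)|^{p+1}\le Ce^{2\eps|r|}$ for $r\le0$.

While $V>0$, the function $q=-V'/V^p$ satisfies
\[q'=1-\eps q+pq^2V^{p-1},\qquad q(0)=0 .\]
The right side is positive at $q=0$. It is negative at $q=2/\eps$ as long as $V\le V_0$. Hence $0\le q\le2/\eps$ for $r\ge0$, and $V$ stays positive and decreasing there. Since $q'\ge1-\eps q$, we have $\liminf q\ge1/\eps$. So $V\to0$, and then $q\to1/\eps$. As $(V^{1-p})'=(p-1)q$,
\[V(r)=(1+o(1))\,\kappa\,(r/\eps)^{-\beta}\qquad\text{as }r\to+\infty .\]

Put $u(x,t)=V(-x_1-\eps t)$. This is a spatially nonconstant classical solution of \eqref{F}, and $|u|\le Ce^{\eps|x|}$ for $t<0$. Finally,
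\[u_\lambda(x,t)=\lambda^{2\beta}V(-\lambda x_1-\eps\lambda^2t)\to\kappa(-t)^{-\beta}\]
locally uniformly in $\R^n\times(-\infty,0)$ as $\lambda\to\infty$. \qed

\end{document}
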